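\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\Wu}{\mathcal W^{\mathrm{un}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[Rogers-Ramanujan bases for $W$-algebras]
{The $A_{k-1}$ Rogers-Ramanujan identities and bases for $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
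We construct monomial bases with difference conditions for all the
irreducible modules of the minimal models $W_k(k,k+\ell)$, whose characters
are the products in the $A_{k-1}$ Rogers-Ramanujan and Andrews-Gordon
identities. Counting these monomials by degree and number of factors gives
the two-variable series that Corteel and Welsh attached to cylindric
partitions.
\end{abstract}

\maketitle

\section{Introduction}

For $i=0,1$, the Rogers-Ramanujan identities state that
\begin{equation}\label{RR}
\sum_{n\ge0}\frac{q^{n(n+i)}}{(q;q)_n}=\frac1{(q^{1+i},q^{4-i};q^5)_\infty},
\end{equation}
where $(a;q)_n=\prod_{0\le j<n}(1-aq^j)$ and $(a,b;q)_n=(a;q)_n(b;q)_n$.
The two products are the characters of the irreducible modules of the
Virasoro minimal model $(2,5)$. The sums reflect the structure of these
modules: the vectors
\begin{equation}\label{FNObasis}
L_{-m_n}\cdots L_{-m_1}v,\qquad m_1>i,\quad m_{j+1}-m_j\ge2,
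\end{equation}
form a basis, and the index $n$ in \eqref{RR} is the number of factors.
This result and its extension to the Andrews-Gordon identities are due to
Feigin, Nakanishi and Ooguri \cite{FNO} and to Feigin and Frenkel \cite{FF}.

Now fix coprime integers $k,\ell\ge2$, and put $t=k+\ell$. In higher rank
the Virasoro model is replaced by $\W=W_k(k,t)$, the simple principal
$W$-algebra of $\mathfrak{sl}_k$ at level $-k+t/k$. Its characters are again
products. Andrews, Schilling and Warnaar \cite{ASW} found sum sides for
$k=3$. Corteel and Welsh \cite{CW} rederived and completed their identities
for $\ell=4$ by means of the series
\[
G_c(y,q)=(yq;q)_\infty\sum_\Lambda y^{\max(\Lambda)}q^{|\Lambda|},
\]
where $\Lambda$ runs over the cylindric partitions of profile $c$. For
instance, they proved that
\begin{equation}\label{CWsum}
G_{(4,0,0)}(y,q)=\sum_{n_1,n_2\ge0}y^{n_1}
\frac{q^{n_1^2+n_2^2-n_1n_2+n_1+n_2}}{(q;q)_{n_1}}\gauss{2n_1}{n_2},
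\end{equation}
the last factor being a Gaussian polynomial. Many more sums are now known:
see Warnaar \cite{War} for $k=3$, and Huang, Lau and Ono \cite{HLO} for an
identity for each pair $(k,\ell)$.

These identities do not come with an analogue of \eqref{FNObasis}. Jacob and
Mathieu \cite{JM} described a basis for $W_3(3,7)$ through its coincidence
with the Virasoro model $(3,14)$, and left the other models $W_3(3,t)$ open.
Cylindric partitions do label eigenbases of modules over the quantum toroidal
algebra and the affine Yangian of $\mathfrak{gl}_1$ \cite{FFJMM,Pro}. However,
those modules contain an extra free boson, which accounts for a factor
$1/(q;q)_\infty$, and the eigenvectors are not given as monomials in modes.

In this paper we give such an analogue for all $k$ and $\ell$, and for every
irreducible module. Let $\Gamma=\{ak+b\ell:a,b\in\Z_{\ge0}\}$. A \emph{shape}
is a nonempty proper subset $\nu$ of $\Z$ that is closed under subtracting
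$k$ and $\ell$. Its \emph{size} $|\nu|\in\Z$ is defined by requiring that
$\Z\setminus\Gamma$ has size $0$ and that adding one element increases the
size by $1$. Given a shape $\lambda$, a chain of shapes
$\lambda=\nu^0\subseteq\nu^1\subseteq\dots\subseteq\nu^n$, with $n\ge0$, is
\emph{admissible} if, with $\nu^{n+1}=\Z$,
\begin{equation}\label{adm}
\text{some element of $\nu^j\setminus\nu^{j-1}$ exceeds some element of
$\nu^{j+1}\setminus\nu^j$}
\end{equation}
for each $1\le j\le n$. For $u\in\W$ of weight $d$ we write
$Y(u,z)=\sum_m u_mz^{-m-d}$, and we extend the notation $u_m$ linearly.

\begin{thm}\label{main}
There are a graded subspace $U\subset\W$ of dimension $\frac1t\binom tk$,
containing the vacuum, and a vector $u^\nu\in U$ for each shape $\nu$, with
the following property. Put $E_\nu=u^\nu_{-|\nu|}$. The irreducible
$\W$-modules $M_\lambda$, with highest weight vectors $v_\lambda$, can be
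labelled by the shapes $\lambda$ of size $0$ so that the vectors
\[
E_{\nu^n}\cdots E_{\nu^1}v_\lambda,\qquad
\lambda\subseteq\nu^1\subseteq\dots\subseteq\nu^n\ \text{admissible},
\]
form a basis of $M_\lambda$.
\end{thm}

For example, let $(k,\ell)=(2,3)$. Then $U$ is spanned by the vacuum and the
Virasoro vector. The shapes of size $m$ are $\Z_{\le m}$ and
$\Z_{<m}\cup\{m+1\}$. Condition \eqref{adm} forces $\nu^1,\dots,\nu^n$ to be
of the second kind, with sizes at least $2$ apart, and we get
\eqref{FNObasis}.

As in \eqref{RR}, the number of factors is visible on the sum side. Let
$M_\lambda^{(n)}$ be the span of the vectors obtained by applying at most $n$
modes of elements of $U$ to $v_\lambda$, and let $M_\lambda^{(-1)}=0$.
Characters are normalized so that $v_\lambda$ has degree $0$. The profile
$c(\lambda)$ is defined in Section \ref{prod}.

\begin{thm}\label{refined}
For every shape $\lambda$ of size $0$,
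\[
\sum_{n\ge0}y^n\ch\bigl(M_\lambda^{(n)}/M_\lambda^{(n-1)}\bigr)
=G_{c(\lambda)}(y,q).
\]
\end{thm}

For $W_3(3,7)$, the space $U$ has a basis of weights $0,2,3,4,6$. The index
$n_1$ in \eqref{CWsum} thus counts modes of these fields in the vacuum module.

Both results come from a straightening law. It has the same form as the one
of Sottile and Sturmfels \cite{SS} for rational curves in a Grassmannian,
although our operators do not commute.

\begin{thm}\label{straight}
On every irreducible $\W$-module we have
\begin{equation}\label{linear}
\sum_{|\nu|=m}E_\nu=\delta_{m,0}\qquad(m\in\Z).
\end{equation}
Moreover, if $\nu\not\subseteq\mu$ and $v$ is homogeneous, then
\begin{equation}\label{law}
E_\mu E_\nu v\in\operatorname{span}\bigl\{E_{\mu'}E_{\nu'}v:\
|\nu'|<|\nu|,\ |\mu'|+|\nu'|=|\mu|+|\nu|\bigr\}.
\end{equation}
\end{thm}

We deduce \eqref{law} from explicit quadratic relations, which together with
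\eqref{linear} turn out to define the modules (Corollary \ref{pres}). The
relations show that the admissible monomials span. Their independence then
follows from the known characters, so we do not claim a new proof of the
product formula.

Section \ref{prod} counts admissible chains and recalls the product side.
In Section \ref{jack} we study a ring with a basis indexed by shapes. We use
it in Section \ref{fields} to construct the operators $E_\nu$, and in Section
\ref{quad} to obtain their relations. The three theorems are proved in
Section \ref{sum}.

\section{Cylindric partitions and the product side}\label{prod}

Let $c=(c_1,\dots,c_k)$ be a composition of $\ell$ into nonnegative parts.

\begin{dfn}[\cite{GK,CW}]
A cylindric partition of profile $c$ is a tuple
$\Lambda=(\pi^{(1)},\dots,\pi^{(k)})$ of partitions with
$\pi^{(i)}_j\ge\pi^{(i+1)}_{j+c_{i+1}}$ for all $i$ and $j$, where $i$ is
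read modulo $k$. We write $|\Lambda|$ for the sum of its entries and
$\max(\Lambda)$ for the largest one.
\end{dfn}

Sorting by residues modulo $k$, we can write any shape uniquely as
\[
\nu=\bigcup_{i=1}^k\{kj+\ell(i-1):j<\nu_i\},\qquad
\nu_1\ge\dots\ge\nu_k\ge\nu_1-\ell.
\]
All such integer vectors occur, and $|\nu|=\nu_1+\dots+\nu_k$. We identify
$\nu$ with this vector and put
\[
c(\nu)=(\ell+\nu_k-\nu_1,\ \nu_1-\nu_2,\ \dots,\ \nu_{k-1}-\nu_k).
\]
The translate $\nu+m\subset\Z$ has size $|\nu|+m$. Two shapes have the same
profile exactly when they are translates by a multiple of $k$, while
translation by $\ell$ rotates the profile. Hence the shapes of any given size
are in bijection with the profiles up to rotation. Their number is
$N=\frac1t\binom tk$.

Put $f=k\ell-k-\ell$. It is classical that $s\in\Gamma$ if and only if
$f-s\notin\Gamma$. Therefore the shape
\[
\omega_m=\Z\setminus(m+\Gamma)=(m+f)-\Gamma,
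\]
of size $m$, is both the largest shape omitting $m$ and the smallest shape
containing $m+f$.

The next statement is an instance of Stanley's theory of $P$-partitions
\cite{Sta}.

\begin{proposition}\label{count}
If $|\lambda|=0$, then
\[
G_{c(\lambda)}(y,q)=\sum y^nq^{|\nu^1|+\dots+|\nu^n|},
\]
where the sum is over the admissible chains
$\lambda\subseteq\nu^1\subseteq\dots\subseteq\nu^n$.
\end{proposition}

\begin{proof}
The rule $\pi^{(i)}_j=\#\{a:\nu^a_i\ge\lambda_i+j\}$ is a bijection from all
chains $\lambda\subsetneq\nu^1\subseteq\dots\subseteq\nu^n$ to the cylindric
partitions of profile $c(\lambda)$ with largest entry $n$. It satisfies
$|\Lambda|=\sum_a|\nu^a|$.

Given such a chain, list the sets
$\nu^1\setminus\lambda,\ \nu^2\setminus\nu^1,\dots,\ \Z\setminus\nu^n$ one
after the other, each in increasing order. The union of $\lambda$ with any
initial segment of the list is a shape. The segments that end at a descent
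give an admissible chain, and this is the only admissible chain with the same
list. The chains with this list are obtained from it by inserting an arbitrary
finite multiset of nonempty initial segments. The insertions contribute the
factor $1/(yq;q)_\infty$.
\end{proof}

We need the following known facts. The classification and the characters are
due to Frenkel, Kac and Wakimoto and to Arakawa, and the product formula for
cylindric partitions to Borodin. The two are compared by Foda and Welsh.

\begin{thm}[\cite{FKW,Ara1,Ara2,Bor,FW}]\label{known}
The irreducible $\W$-modules are in bijection with the profiles $c$ up to
rotation. Each is graded by $\Z_{\ge0}$, with a one-dimensional component of
degree $0$. The module corresponding to $c=c(\lambda)$ has character
\[
G_c(1,q)=\frac{(q^t;q^t)_\infty^{k-1}}{(q;q)_\infty^{k-1}}
\prod_{1\le i<j\le k}
(q^{\lambda_i-\lambda_j+j-i},q^{t-\lambda_i+\lambda_j-j+i};q^t)_\infty .
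\]
\end{thm}

\section{A ring of Jack polynomials}\label{jack}

Put $\theta=-\ell/k$. Let $\Sym_n$ be the ring of symmetric Laurent
polynomials over $\C$ in $x_1,\dots,x_n$, and let $\Sym_n^+$ be the subring of
polynomials. Write $p_m=\sum_ix_i^m$, $l_m=\sum_ix_i^m\partial_i$ and
\begin{align*}
D&=\sum_i\partial_i^2+2\theta\sum_{i<j}\frac{\partial_i-\partial_j}{x_i-x_j},\\
H&=\sum_i(x_i\partial_i)^2
+\theta\sum_{i<j}\frac{x_i+x_j}{x_i-x_j}(x_i\partial_i-x_j\partial_j).
\end{align*}
With $\Delta=\prod_{i<j}(x_i-x_j)$ we have the standard identity
\begin{equation}\label{gauge}
\Delta^\theta D\Delta^{-\theta}
=\sum_i\partial_i^2+2\theta(1-\theta)\sum_{i<j}(x_i-x_j)^{-2}.
\end{equation}
A direct computation gives
\begin{equation}\label{DtoH}
[D,p_{m+1}]=2(m+1)l_m+D(p_{m+1}),\qquad
[D,l_3]\in6H-2\theta p_1l_0+\C l_1 .
\end{equation}
So $l_0$ and $H$ belong to the algebra generated by $D,p_1,p_2,\dots$.
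The operator $H$ is triangular on monomial symmetric functions for the
dominance order. It is therefore locally finite, with eigenvalues
\begin{equation}\label{eigen}
\varepsilon_\mu=\sum_i\mu_i\bigl(\mu_i+\theta(n+1-2i)\bigr)\in\tfrac1k\Z .
\end{equation}

For the rest of this section $n=k$. Let $P_\mu$, for integers
$\mu_1\ge\dots\ge\mu_k$, be the Jack polynomials \cite[VI.10]{Mac}. They
satisfy $HP_\mu=\varepsilon_\mu P_\mu$, and adding $1$ to all the parts of
$\mu$ multiplies $P_\mu$ by $x_1\cdots x_k$. When $\mu_k=0$, their denominators
are products of factors $a+b\theta$ with $a,b\in\Z$ and $0<b<k$, so they are
all defined at our value of $\theta$. Feigin, Jimbo, Miwa and Mukhin
\cite[Theorem 3.1]{FJMM} proved that
\[
I=\operatorname{span}\{P_\mu:\mu_k\ge0,\ \mu_1-\mu_k>\ell\}
\]
is an ideal of $\Sym_k^+$ that is stable under $D$. (In their notation,
$I=I^{(k-1,\ell+1)}_k$ and $D=w^{(3)}_{-2}$.) Put
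\[
\cP^+=\Sym_k^+/I,\qquad\cP=\Sym_k/I\Sym_k .
\]
The $P_\nu$ indexed by shapes form a basis of the graded ring $\cP$, and those
with $\nu\supseteq\omega_0$ form a basis of $\cP^+$. For a shape with $\nu_k=0$,
viewed as a partition with conjugate $\nu^{\mathsf t}$, we have
\[
P_\nu(1,\dots,1)=\prod_{i=1}^{k-1}\prod_{j=1}^{\nu_i}
\frac{(k-i+1)\theta+j-1}{(\nu^{\mathsf t}_j-i+1)\theta+\nu_i-j}\ne0 .
\]

In the Pieri rule for $p_1P_\nu$, the coefficient of the term in which $\nu_j$
is increased by $1$ is
\[
\prod_{i<j}\frac{\bigl((j-i-1)\theta+\nu_i-\nu_j\bigr)
\bigl((j-i+1)\theta+\nu_i-\nu_j-1\bigr)}
{\bigl((j-i)\theta+\nu_i-\nu_j-1\bigr)\bigl((j-i)\theta+\nu_i-\nu_j\bigr)} .
\]
It is finite and nonzero when $\nu$ and the new vector are shapes. Since
$P_\nu(x^{-1})=P_{(-\nu_k,\dots,-\nu_1)}(x)$, there is a similar rule for
$p_{-1}$. From now on we rescale so that $P_\nu(1,\dots,1)=1$ for every shape.
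On $\cP$ we can write
\[
p_1=\sum_{s\in\Z}\mathsf a_s,\qquad p_{-1}=\sum_{s\in\Z}\mathsf r_s .
\]
Here $\mathsf a_sP_\nu$ is a nonzero multiple of $P_{\nu\cup\{s\}}$ if $s$ is
\emph{addable}, that is, if $s\notin\nu$ and $\nu\cup\{s\}$ is a shape.
Otherwise it is zero. In the same way $\mathsf r_s$ removes $s$. By
\eqref{eigen}, adding $s$ increases $\varepsilon_\nu$ by
$2s/k+1+\theta(k-1)$. Consequently:
\begin{equation}\label{split}
\begin{gathered}
\text{on each graded component of $\cP$, the maps $\mathsf a_s$ and
$\mathsf r_s$ are}\\
\text{polynomials in $\ad H$ applied to $p_1$ and $p_{-1}$, respectively.}
\end{gathered}
\end{equation}

Let $z=p_1/k$ and $\bar p_m=\sum_i(x_i-z)^m$, and let $R\subset\cP^+$ be the
subalgebra generated by the $\bar p_m$. This is the spherical part of a
finite-dimensional module of Berest, Etingof and Ginzburg \cite{BEG}. We prove
directly what we need about it.

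\begin{proposition}\label{ring}
\begin{enumerate}
\item We have $\cP^+=R[z]$, $\cP=R[z^{\pm1}]$ and $\dim R=N$. The top
component of $R$ has degree $f+1$ and dimension $1$.
\item Let $\tau(g)$ be the coefficient of $P_{\omega_f}$ in $g\in\cP$. Then
$\tau=\Res_{z=0}\tr$ for a linear form $\tr$ on $R$ supported in degree $f+1$.
Moreover $D=\frac1k\partial_z^2+\bar D$, where $\bar D$ acts on $R$ and is
self-adjoint for the form $\tr(gh)$.
\item Let $\zeta=z\,(x_1\cdots x_k/z^k)^{1/k}\in\cP$. Then
$\zeta P_\nu=P_{\nu+1}$, where $\nu+1$ is the translate of the set $\nu$.
\item The only proper graded ideal of $\cP^+$ that is stable under $D$ is
zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ideal $I$ is stable under $l_0=\partial_z$, so $\cP^+=R[z]$. Hence
$\dim R_{\le m}$ is the number of shapes of size $m$ that contain $\omega_0$.
A shape fails to contain $\omega_0$ exactly when it omits $f$, that is, when
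it lies in $\omega_f$. So this number is $N$ for $m>f$, and $N-1$ for $m=f$.
In particular $x_1\cdots x_k-z^k$ is nilpotent. Thus $\cP=R[z^{\pm1}]$, and
the binomial series defining $\zeta$ terminates.

(2) The form $\tau$ is supported in degree $f$ and vanishes on $R[z]$, which
gives the first claim. The decomposition of $D$ comes from translation
invariance. We have $\bar D\bar p_2=2(k-1)(1+k\theta)=-2(f+1)$. So
$\bar p_2/2$, $\deg-(f+1)/2$ and $-\bar D/2$ form an
$\mathfrak{sl}_2$-triple on $R$. Let it act on $R\otimes R$, with the signs of
$\bar p_2$ and $\bar D$ reversed on the second factor. The linear form
$g\otimes h\mapsto\tr(gh)$ has weight zero and is killed by
$\bar p_2\otimes1-1\otimes\bar p_2$. As $R$ is finite-dimensional, this form
is invariant. So it is killed by $\bar D\otimes1-1\otimes\bar D$.

(3) We have
\begin{equation}\label{zetaH}
\zeta^{-1}H\zeta=H+\tfrac2k\,l_1+\tfrac1k .
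\end{equation}
Since $\zeta$ commutes with $p_{\pm1}$, it follows that
$\zeta\mathsf a_s=\mathsf a_{s+1}\zeta$ and
$\zeta\mathsf r_s=\mathsf r_{s+1}\zeta$. The complement of a shape is the
union of the sets $s+\Gamma$ over its addable elements $s$. So $\omega_m$ is
the only shape with no addable element other than $m$. Therefore
$\zeta P_{\omega_0}$ is a multiple of $P_{\omega_1}$. By adding and removing
elements, $\zeta P_\nu$ is a multiple of $P_{\nu+1}$ for all $\nu$. Evaluation
at $(1,\dots,1)$ fixes the constant.

(4) Such an ideal is stable under $\partial_z$, so it equals $K[z]$ for a
proper graded ideal $K$ of $R$. By \eqref{DtoH} and \eqref{split},
$K[z^{\pm1}]$ is stable under all $\mathsf a_s$. Suppose that it contains a
nonzero homogeneous element, and choose one that involves the fewest $P_\nu$.
If two distinct shapes have the same size, then some $s$ is addable to the
first and not to the second, since otherwise the second would be contained in
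the first. Applying $\mathsf a_s$ would shorten our element without killing
it. So this element is a multiple of a single $P_\nu$. But
$P_\nu-z^{|\nu|}$ is nilpotent, so $P_\nu$ is a unit. This is a contradiction.
\end{proof}

\section{The fields}\label{fields}

We now construct an element $\phi\in\W\otimes R$. The relation between free
fields, screening integrals and Calogero-Sutherland operators that we use goes
back to Awata, Matsuo, Odake and Shiraishi \cite{AMOS}. The operator $A$ below
is a rational version of the cubic Hamiltonian of \cite{EPSS,SV,MO}.

Let $b_i(z)=\sum_nb_{i,n}z^{-n-1}$, for $1\le i\le k$, be free bosons with
$[b_{i,m},b_{j,n}]=m\delta_{ij}\delta_{m+n,0}$, and put $J=b_1+\dots+b_k$. For
$\mu\in\C^k$, let $\cF_\mu$ be the Fock module with highest weight vector
$e^\mu$, and let $T$ be the translation operator. For the moment $\beta\ne0$
is arbitrary, and
\[
\theta=1-\beta^2,\qquad\alpha=\beta-\beta^{-1},\qquad
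\gamma=(\beta,\dots,\beta).
\]
The coefficients $U_1,\dots,U_k$ of the Miura operator
\[
(\alpha\partial+b_1)\cdots(\alpha\partial+b_k)
=\sum_jU_j\,(\alpha\partial)^{k-j}
\]
freely generate a vertex subalgebra $\Wu\otimes\cH$ of $\cF_0$ \cite{FL,AM}.
Here $\cH$ is generated by $J$, and $\Wu$ is the universal principal
$W$-algebra of $\mathfrak{sl}_k$ at level $-k+\beta^2$, realized in the bosons
$b_i-J/k$. We write $\cH_{m\gamma}$ for the $\cH$-module generated by
$e^{m\gamma}$.

Modulo total derivatives, $U_3-U_1U_2+\frac13U_1^3$ equals
$\frac13\sum_ib_i^3-\alpha\sum_{i<j}b_i\partial b_j$. Hence the operators
\[
Q=\Res_z\Bigl(\frac\beta3\sum_i{:}b_i^3{:}+\theta\sum_{i<j}b_i\partial b_j\Bigr),
\qquad
A=Q+\theta\sum_{n\ge0}(n+1)J_{-n-2}J_n
\]
act on modules over $\Wu\otimes\cH$. Being the residue of a field, $Q$
satisfies $[Q,Y(a,z)]=Y(Qa,z)$. We have $Ae^0=0$, and $[J_1,A]=2\beta T$ on
Fock modules. Furthermore
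\[
Qe^\mu=\Bigl(\beta\sum_i(\mu_ib_{i,-1}^2+\mu_i^2b_{i,-2})
+\theta\sum_{i<j}(\mu_ib_{j,-2}-\mu_jb_{i,-2})\Bigr)e^\mu .
\]
Let $\epsilon_i$ be the unit vectors of $\C^k$. For $V=e^{\beta\epsilon_k}$
and $S_a=e^{\beta(\epsilon_a-\epsilon_{a+1})}$, this formula becomes
\begin{equation}\label{QV}
QV=T^2V-\theta\beta J_{-2}V,\qquad
QS_a=\beta\,T\bigl((b_{a,-1}+b_{a+1,-1})S_a\bigr).
\end{equation}

Let $X(x)$ be an operator-valued series in finitely many variables $x_i$, and
let $\mathcal D$ be a differential operator in these variables. We say that
$X$ has \emph{type} $\mathcal D$ if
\begin{equation}\label{type}
\begin{aligned}
{}[J_n,X]&=\beta p_n(x)X\qquad(n\in\Z),\\
[A,X]&=\mathcal DX+2\theta\beta\sum_{n\ge0}(n+1)p_{-n-2}(x)XJ_n .
\end{aligned}
\end{equation}
Given the first line, the second is equivalent to
\begin{equation}\label{type2}
[Q,X]=\mathcal DX-\theta\beta\sum_i{:}\partial J(x_i)X{:}\,.
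\end{equation}
If $X(x)$ and $X'(x')$ have types $\mathcal D$ and $\mathcal D'$, then moving
$J_n$ past $X'$ shows that $X(x)X'(x')$ has type
\begin{equation}\label{product}
\mathcal D+\mathcal D'+2\theta(1-\theta)\sum_{i,j}(x_i-x'_j)^{-2}.
\end{equation}

By a \emph{word} $\bw$ we mean a product of operators taken from
$A,J_1,J_2,\dots$. Let $\bw^\circ$ be the operator on $\Sym_k^+$ obtained by
reversing the word and replacing $A$ by $D$ and $J_n$ by $\beta p_n$. Let
$\langle\,\cdot\,\rangle$ denote the coefficient of $e^\gamma$ in $\cF_\gamma$.

\begin{proposition}\label{moments}
For every word, $\langle\bw e^\gamma\rangle=(\bw^\circ1)(0)$.
\end{proposition}

\begin{proof}
Both sides are polynomials in $\beta$, so we may assume that $\theta$ is real
and large. Take variables $x^{(a)}=(x^{(a)}_1,\dots,x^{(a)}_a)$ on levels
$0\le a\le k$, with $x^{(k)}=x$, and consider
\[
\Omega=V(x_1)\cdots V(x_k)\prod_{a=1}^{k-1}\prod_{i=1}^aS_a(x^{(a)}_i)\;e^0 .
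\]
By \eqref{QV}, $V(x_i)$ has type $\partial_i^2$. The field $S_a$ commutes with
$J$, and its commutator with $A$ is a total derivative. By \eqref{product} and
\eqref{gauge},
\begin{equation}\label{Omega}
J_n\Omega=\beta p_n(x)\Omega\quad(n\ge0),\qquad
A\Omega=\Delta^\theta D\Delta^{-\theta}\Omega
+\sum_{a<k}\sum_i\frac{\partial\Omega_{a,i}}{\partial x^{(a)}_i},
\end{equation}
where $\Omega_{a,i}$ is obtained from $\Omega$ by replacing one $S_a$ by
$\beta(b_{a,-1}+b_{a+1,-1})S_a$.

We continue these identities analytically to the real region in which
consecutive levels interlace. There, up to a constant,
\[
\Omega=\Delta_k^{1-\theta}\sigma^{\theta-1}
\exp\Bigl(\beta\sum_{a=1}^k\sum_{n>0}\frac{b_{a,-n}}n
\bigl(p_n(x^{(a)})-p_n(x^{(a-1)})\bigr)\Bigr)e^\gamma,
\]
where
\[
\Delta_a=|\Delta(x^{(a)})|,\qquad
K_a=\prod_{i,j}|x_i^{(a)}-x_j^{(a+1)}|,\qquad
\sigma=\prod_{a=1}^{k-1}K_a/\Delta_a^2 .
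\]
The components of $\Omega_{a,i}$ have the same prefactor. Their other factors
have at most simple poles, where two variables on adjacent levels meet.

We next check that \eqref{Omega} can be integrated over the levels $a<k$. The
residues $r_1,\dots,r_{a+1}$ of $\prod_i(w-x_i^{(a)})/\prod_j(w-x_j^{(a+1)})$
are positive with sum $1$, and their product is $K_a/\Delta_{a+1}^2$. So
$K_a\le\Delta_{a+1}^2$. Interlacing also gives $K_a=O(\Delta_a^2)$ for bounded
$x$: compare the distance from $x_i^{(a)}$ to each inner point of $x^{(a+1)}$
with its distance to the next point of $x^{(a)}$ beyond. Hence, for every $a$,
\[
\sigma=K_a\prod_{b<a}\frac{K_b}{\Delta_{b+1}^2}\prod_{b>a}\frac{K_b}{\Delta_b^2}
=O(K_a).
\]
Thus $\sigma$ is at most a constant times the least distance between two
variables on equal or adjacent levels. For large $\theta$, it follows that the
components of $\Omega$ and $\Omega_{a,i}$, extended by zero, are of class
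$C^2$ as long as the $x_i$ are distinct. So the total derivatives integrate to
zero, and we may differentiate under the integral.

Anderson \cite{And} showed that the measure $\Delta_aK_a^{\theta-1}dx^{(a)}$
has total mass a constant times $\Delta_{a+1}^{2\theta-1}$, and that under it
the $r_j$ have the Dirichlet distribution with parameters
$(\theta,\dots,\theta)$. Since
$\prod_i(w-x_i^{(a)})=\sum_jr_j\prod_{h\ne j}(w-x_h^{(a+1)})$, the average of
a symmetric polynomial in $x^{(a)}$ is a symmetric polynomial in $x^{(a+1)}$.
We integrate the levels $1,\dots,k-1$ in turn. Up to a nonzero constant, the
result is $\Delta_k^\theta\Psi(x)$, where the component of $\Psi$ of degree
$d$ in $\cF_\gamma$ is a homogeneous symmetric polynomial of degree $d$, and
$\Psi(0)=e^\gamma$. By \eqref{Omega}, $A\Psi=D\Psi$ and
$J_n\Psi=\beta p_n\Psi$. So $\bw\Psi=\bw^\circ\Psi$. Now take the coefficient
of $e^\gamma$ and put $x=0$.
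\end{proof}

From now on $\beta^2=t/k$. Then $\theta=-\ell/k$ as in Section \ref{jack}, and
$\W$ is the simple quotient of $\Wu$.

\begin{lemma}\label{symbols}
\begin{enumerate}
\item If $m\in\Wu\otimes\cH_\gamma$ and $\langle\bw m\rangle=0$ for all words,
then the image of $m$ in $\W\otimes\cH_\gamma$ is zero.
\item Project the vectors $\bw e^\gamma$ to $\Wu$ by taking the coefficient of
$e^\gamma$ in $\cH_\gamma$. The resulting vectors strongly generate $\Wu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a homogeneous operator has \emph{order} at most $j$ if it is a
possibly infinite sum of normally ordered monomials of length at most $j$ in
the $b_{i,n}$. Let $B^j_n$ be the $n$th mode of $\sum_i{:}b_i^j{:}$. By Wick's
theorem, the commutator of operators of orders $j$ and $j'$ has order at most
$j+j'-2$, and modulo lower order
\begin{equation}\label{Wick}
[B^3_m,B^j_n]\equiv\frac{3j}{j+1}\bigl((j-1)m-2n\bigr)B^{j+1}_{m+n}.
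\end{equation}
Note that $J_n=B^1_n$ and $A\equiv\frac\beta3B^3_{-2}$.

(1) As $\Wu$ has no vectors of weight one, it has a nonzero invariant bilinear
form, whose radical is the maximal ideal \cite{Li}. We get an invariant pairing
of $\Wu\otimes\cH_{-\gamma}$ with $\Wu\otimes\cH_\gamma$. It suffices to show
that the adjoints of words, applied to $e^{-\gamma}$, span the first space.

We have $J_n^\dagger=-J_{-n}$. Also $A^\dagger\equiv-\frac\beta3B^3_2$, since
the other terms in $A^\dagger$ are quadratic in $J$ or are modes of vectors of
weight at most $2$. By \eqref{Wick}, for $1\le j\le k$ and $n\ge j$, the
operator $(\ad A^\dagger)^{j-1}J_{-n-2(j-1)}$ is a nonzero multiple of
$B^j_{-n}$ modulo lower order. Apply ordered products of these operators to
$e^{-\gamma}$. Up to nonzero constants, the terms of highest polynomial degree
are the monomials in the elements $T^{n-j}\sum_ib_{i,-1}^j$, which are
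algebraically independent. We obtain linearly independent vectors with
generating function $\prod_{j=1}^k1/(q^j;q)_\infty$, and this is the character
of $\Wu\otimes\cH$.

(2) By \eqref{Wick}, $(\ad A)^jJ_j$ is a nonzero multiple of $B^{j+1}_{-j}$
modulo lower order. It kills $e^0$, so none of its monomials consists only of
creation operators. Its value on $e^\gamma$ therefore has as its term of
highest polynomial degree a nonzero multiple of $\sum_ib_{i,-1}^je^\gamma$.
The projection to $\Wu$ has weight $j$, with leading term proportional to
$\sum_i(b_{i,-1}-J_{-1}/k)^j$. By the same count as in (1), these vectors for
$2\le j\le k$ are strong generators.
\end{proof}

\begin{proposition}\label{Phi}
There is an element
$\Phi\in\prod_{d\ge0}(\W\otimes\cH_\gamma)_d\otimes\cP^+_d$, with constant
term $e^\gamma$, such that
\begin{equation}\label{Ward}
A\Phi=D\Phi,\qquad J_n\Phi=\beta p_n\Phi\quad(n\ge0).
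\end{equation}
\end{proposition}

\begin{proof}
Each word defines a linear form $\xi_\bw(g)=(\bw^\circ g)(0)$ on $\cP^+$. The
common kernel of these forms is a proper graded ideal that is stable under
$D$. By Proposition \ref{ring}(4), they span the graded dual of $\cP^+$.
Suppose that $\sum a_\bw\xi_\bw=0$. By Proposition \ref{moments}, for any word
$\bw'$,
\[
\Bigl\langle\bw'\sum a_\bw\bw e^\gamma\Bigr\rangle
=\sum a_\bw\xi_\bw(\bw'^{\circ}1)=0 .
\]
By Lemma \ref{symbols}(1), $\xi_\bw\mapsto\bw e^\gamma$ thus defines a graded
linear map to $\W\otimes\cH_\gamma$. Let $\Phi$ be the corresponding tensor.
Then \eqref{Ward} follows from $\xi_{A\bw}=\xi_\bw\circ D$ and
$\xi_{J_n\bw}=\xi_\bw\circ\beta p_n$, the case $n=0$ being clear.
\end{proof}

From $[J_1,A]=2\beta T$ and $[D,p_1]=2\partial_z$ we get $T\Phi=\partial_z\Phi$.
So $\Phi=e^{zT}\Phi_0$ with $\Phi_0\in\W\otimes\cH_\gamma\otimes R$. The
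equations $J_n\Phi_0=\beta\bar p_n\Phi_0$ determine the dependence on the
boson:
\begin{equation}\label{factor}
\Phi_0=\phi\cdot\exp\Bigl(\frac\beta k\sum_{n>0}\frac{\bar p_nJ_{-n}}n\Bigr)e^\gamma,
\qquad\phi\in\bigoplus_d\W_d\otimes R_d .
\end{equation}
The component of $\phi$ of degree $0$ is the vacuum.

\begin{dfn}
Let $U$ be the smallest subspace of $\W$ such that $\phi\in U\otimes R$. The
field $\phi(x)=Y(\phi,z)$ has coefficients in $R[z^{\pm1}]=\cP$, and we define
the operators $E_\nu$ by
\[
\phi(x)=\sum_\nu E_\nu P_\nu(x).
\]
\end{dfn}

Explicitly, write $\phi=\sum_iu^i\otimes r_i$, where the $r_i$ form a
homogeneous basis of $R$. Then $E_\nu=u^\nu_{-|\nu|}$, where $u^\nu$ is the
coefficient of $P_\nu$ in $\sum_iu^i\otimes r_iz^{|\nu|-\deg r_i}$. The
elements $r_iz^{m-\deg r_i}$ form a basis of $\cP_m$, so
\begin{equation}\label{spanU}
\operatorname{span}\{u^\nu:|\nu|=m\}=U\qquad(m\in\Z).
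\end{equation}
Setting $x_1=\dots=x_k=z$ turns $\phi(x)$ into the identity and $P_\nu$ into
$z^{|\nu|}$. This proves \eqref{linear}. Finally, the projection in Lemma
\ref{symbols}(2) sends $\Phi$ to $e^{zT}\phi$, and so
\begin{equation}\label{gen}
U\text{ strongly generates }\W .
\end{equation}

\section{The quadratic relations}\label{quad}

Take two sets $x,x'$ of $k$ variables, with centres $z,z'$, and let
$\cP_2=(\cP\otimes\cP)[(z-z')^{-1}]$. Let $\widehat\cP_2$ be the ring spanned
by the series $\sum C_{\mu\nu}P_\mu(x)P_\nu(x')$ in which $|\mu|+|\nu|$ is
fixed and $|\nu|$ is bounded below. We embed $\cP_2$ in $\widehat\cP_2$ by
expanding in powers of $z'/z$, and put $\tau_2=\tau\otimes\tau$.

Let $\Pi=\prod_{i,j}(x_i-x'_j)$. It equals $(z-z')^{k^2}$ times a unipotent
element of $\cP_2$, so $\Pi^a\in\cP_2$ is defined whenever $k^2a\in\Z$. Its
expansion is
\begin{equation}\label{Piexp}
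\Pi^a=\zeta(x)^{k^2a}\exp\Bigl(-a\sum_{n>0}\frac{p_{-n}(x)p_n(x')}n\Bigr).
\end{equation}
Write $D^{(2)}$ and $H^{(2)}$ for the operators $D$ and $H$ in all $2k$
variables. By \eqref{gauge},
\begin{equation}\label{DD}
\mathbb D:=D_x+D_{x'}+2\theta(1-\theta)\sum_{i,j}(x_i-x_j')^{-2}
=\Pi^\theta D^{(2)}\Pi^{-\theta}.
\end{equation}
In particular $D^{(2)}$, and hence $H^{(2)}$, acts on $\cP_2$ and
$\widehat\cP_2$. Let $\mathcal S\subset\cP\otimes\cP$ be the algebra generated
by the image of $\Sym_{2k}$ and by $(\zeta(x)\zeta(x'))^{\pm1}$. It is stable
under $D^{(2)}$. Put $\kappa=-f/k^2$.

\begin{proposition}\label{relations}
On every irreducible $\W$-module $M$,
\begin{equation}\label{quadratic}
\tau_2\bigl(g\,\Pi^\kappa\phi(x)\phi(x')\bigr)=0\qquad(g\in\mathcal S).
\end{equation}
\end{proposition}

\begin{proof}
Following an idea of Feigin, Jimbo and Miwa \cite{FJM}, we tensor with a
lattice. Since $\gamma\cdot\gamma=t$, the space
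$\bigoplus_{m\in\Z}\W\otimes\cH_{m\gamma}$ is a vertex superalgebra, and
$\Phi_0$ has the parity of $t$. Put $\Phi(x)=Y(\Phi_0,z)$, acting on
$\bigoplus_mM\otimes\cH_{m\gamma}$. At $z=0$, equation \eqref{Ward} gives
\[
Q\Phi_0=\bigl(\tfrac1kT^2+\bar D\bigr)\Phi_0
-\theta\beta\sum_{n\ge0}(n+1)\bar p_nJ_{-n-2}\Phi_0 .
\]
Applying $Y(\,\cdot\,,z)$ yields \eqref{type2} with $\mathcal D=D$. The
commutator formula gives $[J_n,\Phi(x)]=\beta p_n(x)\Phi(x)$. So $\Phi(x)$ has
type $D$, and $\Phi(x)\Phi(x')$ has type $\mathbb D$.

Let $\mathcal M$ be the span of the matrix elements of $\Phi(x)\Phi(x')$
between homogeneous vectors. By locality, $\mathcal M\subset\cP_2$, the poles
at $z=z'$ have bounded order, and exchanging $x$ with $x'$ acts on
$\mathcal M$ by $(-1)^t$. By \eqref{type}, $\mathcal M$ is stable under
multiplication by $\Sym_{2k}$, and then also under $\mathbb D$. For
$C\in\mathcal M$ put
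\[
\{g,C\}=\Res_{z'=0}\Res_{z=z'}(\tr\otimes\tr)(g\,\Pi^\theta C).
\]
We first show that these residues vanish.

Let $\mathcal I$ be the ideal of all $g\in\Sym_{2k}$ with
$\{g,\mathcal M\}=0$. By \eqref{DD}, Proposition \ref{ring}(2) and integration
by parts, $\{D^{(2)}g,C\}=\{g,\mathbb DC\}$. So $\mathcal I$ is stable under
$D^{(2)}$, and hence under $H^{(2)}$. Let $\mathfrak d\subset\Sym_{2k}$ be the
ideal of the locus where all $2k$ variables coincide. Its image in
$\cP\otimes\cP$ lies in the ideal generated by $z-z'$ and the nilpotent
elements. As the poles are bounded, $\mathcal I$ contains a power of
$\mathfrak d$.

The $\mathfrak d$-adic completion of $\Sym_{2k}$ contains the unit
\[
\eta=(x_1\cdots x_kx_1'\cdots x_k')^{1/2k},\qquad
\eta\equiv\tfrac12(z+z')\pmod{\mathfrak d},
\]
and $H^{(2)}\eta=\eta/2k$. If $\mathcal I$ were proper, the image of $\eta$
would be an eigenvector of $H^{(2)}$ in $\Sym_{2k}/\mathcal I$ with eigenvalue
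$1/2k$. This is impossible, because $H^{(2)}$ is locally finite on $\Sym_{2k}$
with eigenvalues in $\frac1k\Z$. So $\mathcal I=\Sym_{2k}$. Since
$\zeta(x)\zeta(x')=\eta^2$ in the $(z-z')$-adic completion, every
$g\in\mathcal S$ agrees with an element of $\Sym_{2k}$ modulo any given power
of $z-z'$. Thus $\{g,C\}=0$ for all $g\in\mathcal S$.

Now $\{g,C\}$ is the difference between the values of $\tau\otimes\tau$ on the
two expansions of $g\,\Pi^\theta C$, in powers of $z'/z$ and of $z/z'$.
Exchanging $x$ with $x'$ multiplies $g\,\Pi^\theta C$ by
$(-1)^{k\ell+k+\ell}$, which is $-1$ since $k$ and $\ell$ are not both even.
The two values are therefore opposite as well as equal, and so
$\tau_2(g\,\Pi^\theta C)=0$.

By \eqref{factor}, $\Phi(x)$ is $\phi(x)$ times the normally ordered product
of the vertex operators of charge $\gamma/k$ at $x_1,\dots,x_k$. The matrix
element of $\Phi(x)\Phi(x')$ from $e^0$ to $e^{2\gamma}$ in the lattice factor
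is thus $\pm\Pi^{t/k^2}\phi(x)\phi(x')$. As $\theta+t/k^2=\kappa$, we obtain
\eqref{quadratic}.
\end{proof}

\section{The sum side}\label{sum}

The remaining arguments use only the relations. By an \emph{$E$-module} we
mean a graded space $M=\bigoplus_{d\ge0}M[d]$ with operators $E_\nu$ of degree
$|\nu|$ that satisfy \eqref{linear} and \eqref{quadratic}. Every irreducible
$\W$-module is an $E$-module.

\begin{proposition}\label{lawprop}
The straightening law \eqref{law} holds in every $E$-module.
\end{proposition}

\begin{proof}
Let $\cC$ be the space of all $C\in\widehat\cP_2$ such that
$\tau_2(g\,\Pi^\kappa C)=0$ for every $g\in\mathcal S$. It is stable under
multiplication by $\Sym_{2k}$. By Proposition \ref{ring}(2), $\mathbb D$ is
self-adjoint for $\tau_2$. So the operator
\[
D'=\Pi^{\theta-\kappa}\,\mathbb D\,\Pi^{\kappa-\theta}
=\Pi^{2\theta-\kappa}D^{(2)}\Pi^{\kappa-2\theta}
\]
satisfies $\tau_2(g\,\Pi^\kappa D'C)=\tau_2((D^{(2)}g)\,\Pi^\kappa C)$, and
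hence preserves $\cC$. By \eqref{DtoH}, so does
$H'=\Pi^{2\theta-\kappa}H^{(2)}\Pi^{\kappa-2\theta}$.

Consider the series in $\cC$ of total degree $m+n$ that have no terms of
$x'$-degree less than $n$. Let $\cC_{m,n}\subseteq\cP_m\otimes\cP_n$ be the
space of their components of bidegree $(m,n)$. Multiplying by
$p_{\pm1}(x)+p_{\pm1}(x')$ shows that
\[
p_1(x)\,\cC_{m,n}\subseteq\cC_{m+1,n},\qquad
p_{-1}(x')\,\cC_{m,n}\subseteq\cC_{m,n-1}.
\]
Up to terms that raise the $x'$-degree, $H^{(2)}$ acts on $\cP_m\otimes\cP_n$
as $H_x+H_{x'}+k\theta(m-n)$. By \eqref{Piexp} and \eqref{zetaH}, the same is
true of $H'$ with a different constant. So $\cC_{m,n}$ is stable under
$H_x+H_{x'}$, and \eqref{split} gives
\begin{equation}\label{moves}
(\mathsf a_s\otimes1)\,\cC_{m,n}\subseteq\cC_{m+1,n},\qquad
(1\otimes\mathsf r_s)\,\cC_{m,n}\subseteq\cC_{m,n-1}.
\end{equation}

We claim that $P_\mu\otimes P_\nu$ can occur in an element of $\cC_{m,n}$ only
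if $\nu\subseteq\mu$. Suppose that it occurs and that $s\in\nu\setminus\mu$.
Then $\mu\subseteq\omega_s$ and $\omega_{s-f}\subseteq\nu$. Use \eqref{moves}
to add elements to $\mu$ and remove elements from $\nu$, one at a time. No
cancellation is possible, because each move is injective on the pairs of
shapes that it does not kill. We obtain an element of $\cC_{s,s-f}$ in which
$P_{\omega_s}\otimes P_{\omega_{s-f}}$ has a coefficient $a\ne0$. Let
$C\in\cC$ be a series with this leading component, and take
$g=(\zeta(x)\zeta(x'))^{2f-s}$. By \eqref{Piexp},
\[
g\,\Pi^\kappa=\zeta(x)^{f-s}\zeta(x')^{2f-s}
+\text{terms of higher $x'$-degree}.
\]
Proposition \ref{ring}(3) now gives $\tau_2(g\,\Pi^\kappa C)=a$. This
contradiction proves the claim.

Finally, let $\nu\not\subseteq\mu$. Let $\xi$ be a linear form on $M$,
supported in the degree of $E_\mu E_\nu v$, that vanishes on the span in
\eqref{law}. The series $\xi(\phi(x)\phi(x')v)$ lies in $\cC$ and has no terms
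of $x'$-degree less than $|\nu|$. By the claim, $\xi(E_\mu E_\nu v)=0$.
\end{proof}

The next proof adapts the usual construction of descent bases for
Stanley-Reisner rings \cite{Gar}.

\begin{proposition}\label{spanning}
Let $M$ be an $E$-module, and let $v\in M[0]$ be a common eigenvector of the
$E_\nu$ with $|\nu|=0$. There is a unique shape $\lambda$ of size $0$ such
that $E_\nu v=\delta_{\nu\lambda}v$ whenever $|\nu|=0$. Every vector
$E_{\nu^n}\cdots E_{\nu^1}v$ is a linear combination of such vectors with at
most $n$ factors that are indexed by admissible chains starting from
$\lambda$.
\end{proposition}

\begin{proof}
By \eqref{linear}, $E_\lambda v\ne0$ for some $\lambda$ of size $0$. If
$\lambda\not\subseteq\nu$, then $E_\nu E_\lambda v=0$ by \eqref{law}, as $M$
has no negative degrees. Hence
\begin{equation}\label{initial}
E_\nu v=0\quad\text{unless }\lambda\subseteq\nu,
\end{equation}
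and \eqref{linear} gives $E_\lambda v=v$.

For the second statement we use induction on $n$, and then on
\[
\sum_{j=1}^n\bigl(|\nu^1|+\dots+|\nu^j|\bigr),
\]
which is nonnegative unless the vector vanishes. If
$\nu^j\not\subseteq\nu^{j+1}$ for some $j$, then \eqref{law} lowers this sum.
If $\nu^1$ does not strictly contain $\lambda$, then either the vector
vanishes by \eqref{initial} or its first factor can be dropped.

There remain the chains $\lambda\subsetneq\nu^1\subseteq\dots\subseteq\nu^n$.
Only finitely many of these have given sizes, and among them we use
descending induction on $\sum_j\sum_{s\in\nu^j\setminus\lambda}s$. Suppose that
\eqref{adm} fails at $j$. Then $\nu^j\setminus\nu^{j-1}$ consists of the
$|\nu^j|-|\nu^{j-1}|$ smallest elements of $\nu^{j+1}\setminus\nu^{j-1}$. Since
$|\nu^j|>0$, relation \eqref{linear} lets us replace $E_{\nu^j}$ by
$-\sum E_\nu$, summed over the other shapes of the same size. Each new
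sequence either is not a chain above $\lambda$, and has already been treated,
or is a chain with a larger sum of elements.
\end{proof}

\noindent{\bf Proof of Theorem \ref{straight}.}
Relation \eqref{linear} was proved in Section \ref{fields}, and \eqref{law}
follows from Propositions \ref{relations} and \ref{lawprop}.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}.}
Let $M$ be an irreducible $\W$-module, with $M[0]=\C v$. Proposition
\ref{spanning} attaches to it a shape $\lambda$ of size $0$. By \eqref{spanU},
$\lambda$ determines the action on $v$ of the zero modes of $U$. By
\eqref{gen}, the image of $U$ generates Zhu's algebra, so $\lambda$ determines
$M$ \cite{Zhu}. There are $N$ irreducible modules by Theorem \ref{known}, and
there are $N$ shapes of size $0$. So each shape occurs exactly once, and we
write $M=M_\lambda$. It also follows that the $u^\lambda$ with $|\lambda|=0$
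are linearly independent. Hence $\dim U=N$, and $U$ has the same graded
dimension as $R$, namely $\frac{1-q}{1-q^t}\gauss tk$.

By \eqref{spanU} and \eqref{gen}, the monomials in the $E_\nu$ applied to
$v_\lambda$ span $M_\lambda$. By Proposition \ref{spanning}, so do the
admissible ones. Proposition \ref{count} then gives
\[
\ch M_\lambda\le G_{c(\lambda)}(1,q)
\]
coefficientwise. By Theorem \ref{known}, the two sides have the same sum over
$\lambda$. So equality holds for each $\lambda$, and the admissible monomials
are linearly independent.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{refined}.}
By \eqref{spanU}, Proposition \ref{spanning} and Theorem \ref{main}, the
admissible monomials with at most $n$ factors form a basis of
$M_\lambda^{(n)}$. Now apply Proposition \ref{count}.
\qed

\medskip

We end by showing that no further relations are needed.

\begin{cor}\label{pres}
An $E$-module that is generated by a one-dimensional component of degree $0$
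is isomorphic to one of the $M_\lambda$.
\end{cor}

\begin{proof}
Let $M[0]=\C v$, and let $\lambda$ be given by Proposition \ref{spanning}. The
submodule of $M\oplus M_\lambda$ generated by $(v,v_\lambda)$ is spanned by
admissible monomials. By Theorem \ref{main}, it projects isomorphically onto
$M_\lambda$. So $M$ is a nonzero quotient of $M_\lambda$, which is irreducible
as an $E$-module by \eqref{spanU} and \eqref{gen}.
\end{proof}

\end{document}
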